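\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Counting Laman Graphs in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Laman graphs are the graphs that are generically minimally rigid in the plane. We give an algorithm that computes the number $L_n$ of labeled Laman graphs on $n$ vertices using $O(n^4)$ arithmetic operations. To our knowledge, exact values were previously available only through exhaustive generation. More generally, the algorithm counts $(k,\ell)$-sparse graphs for $\ell\le k+1$, which include the graphs of arboricity at most $k$. A variant counts the unlabeled graphs in these classes in time $e^{O(\sqrt n)}$.

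We also solve the asymptotic problem: $L_n\sim c\,\gamma^n n^{2n-7/2}$ for explicit constants $c\approx0.0552$ and $\gamma\approx0.3976$. The proof shows that the $3$-core of a random Laman graph contains about $67.2\%$ of its vertices, with Gaussian fluctuations.
\end{abstract}

\section{Introduction}

Connect $n$ generic points of the plane by bars that rotate freely at their ends. By a theorem of Pollaczek-Geiringer~\cite{PG} and Laman~\cite{Laman}, the structure is rigid, and has no redundant bar, exactly when it has $2n-3$ bars and any $v\ge2$ of the points span at most $2v-3$ bars. Graphs with this property are called \emph{Laman graphs}. They play the role for planar rigidity that trees play for connectivity.

Trees are counted by Cayley's formula. For the number $L_n$ of Laman graphs on $n$ labeled vertices, we know of no earlier formula, efficient recurrence, or asymptotic estimate. Exact counts have come from listing the graphs. For example, Capco et al.~\cite{Capco} generated all isomorphism types on up to $12$ vertices; see also~\cite{OEIS}. Since Laman graphs are the bases of a matroid, the algorithm of Anari, Liu, Oveis Gharan, and Vinzant~\cite{ALOV} gives a randomized approximation of $L_n$, but not its exact value. Elementary arguments place the growth rate $(L_n/n^{2n})^{1/n}$ asymptotically between $1/(2e^2)\approx0.068$ and $e^2/16\approx0.462$.

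We solve both the exact and the asymptotic problem. A graph is \emph{$(k,\ell)$-sparse} if every subgraph with $v$ vertices and at least one edge has at most $kv-\ell$ edges. Thus Laman graphs are the $(2,3)$-sparse graphs with $2n-3$ edges.

\begin{theorem}\label{thm:labeled}
There is a deterministic algorithm that, given integers $1\le k\le n$ and $0\le\ell\le\min\{k+1,2k-1\}$, computes for every $m$ the number of $(k,\ell)$-sparse labeled graphs with $n$ vertices and $m$ edges. It uses $O(k^2n^4)$ arithmetic operations on integers with $O(kn\log n)$ bits. In particular, $L_n$ can be computed using $O(n^4)$ arithmetic operations.
\end{theorem}

The $(k,k)$-sparse graphs are the graphs of arboricity at most $k$~\cite{NW}, and the $(k,0)$-sparse graphs are those that can be oriented with all outdegrees at most $k$~\cite{Hakimi}. So the theorem covers these classes as well.

\begin{theorem}\label{thm:unlabeled}
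For the same parameters, the number of $(k,\ell)$-sparse unlabeled graphs with $n$ vertices and $m$ edges can be computed in time $e^{O(\sqrt n)}$.
\end{theorem}

The \emph{core} of a graph is its $3$-core, that is, its largest subgraph of minimum degree at least $3$. It may be empty.

\begin{theorem}\label{thm:asymptotic}
Let $\lambda\approx2.6880$ be the positive solution of $(4-\lambda)(e^\lambda-1-\lambda)=2\lambda^2$, let $s=\lambda/4$, and let $\gamma=2e^{-\lambda/2}/(4-\lambda)$. Then
\[
L_n\sim\frac{\lambda^{5/2}}{\sqrt\pi}\,e^{-2-(1+s)^2}\,\gamma^n\,n^{2n-7/2}.
\]
If $U_n$ is the number of vertices in the core of a uniformly random labeled Laman graph on $n$ vertices, then $(U_n-sn)/\sqrt n$ converges in distribution to a centered normal variable with variance $s(1-s)/(2s-1)$. Moreover, $\Pr(U_n=0)=e^{-\Omega(n)}$.
\end{theorem}

\subsection{A Brief Survey on Laman Graphs}

Henneberg~\cite{Henneberg} described two operations that generate all Laman graphs from a single edge. The first adds a vertex of degree two. The second subdivides an edge and joins the new vertex to a third vertex. The graphs that need only the first operation are those with an empty core, so Theorem~\ref{thm:asymptotic} shows that they are exponentially rare. Sparsity can be tested in polynomial time by pebble games~\cite{LS}.

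The closest asymptotic results concern random graphs. Cain, Sanders, and Wormald~\cite{CSW} and Fernholz and Ramachandran~\cite{FR} showed that a random graph stops being $(2,0)$-sparse when its core reaches average degree $4$. Kasiviswanathan, Moore, and Theran~\cite{KMT} showed that a giant rigid component appears at the same threshold, following first-moment estimates of Theran~\cite{Theran}. Our constant $\lambda$ also appears in that threshold. These results locate the threshold up to $o(n)$ edges, whereas an asymptotic formula for $L_n$ requires control of cores with exactly $2u-3$ edges on $u$ vertices.

On the algorithmic side, H\'ebert-Johnson, Lokshtanov, and Vigoda~\cite{HLV} counted labeled chordal graphs in polynomial time. Recently, Zou et al.~\cite{Zou} treated classes of bounded treewidth that are definable in monadic second-order logic. Laman graphs have unbounded treewidth, and most of them are not chordal.

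\subsection{Methods}

A Laman graph usually has many Henneberg constructions, and their number varies from graph to graph. Chordal graphs have the same problem with elimination orderings. The solution in~\cite{HLV} is \emph{evaporation}: delete everything that is removable simultaneously, so that no choice is made, and protect the part that must survive by an \emph{exception set}. We borrow this terminology for two different notions of removability, the second of which gives a similar peeling process.

For exact counting, an edge is removable if it lies in no minimal non-sparse subgraph. One round of evaporation then leaves a canonical residue, which decides whether the graph is sparse. We combine this with a M\"obius expansion over connected subgraphs, in the style of the Mayer expansion (see~\cite{SS}). Only residues contribute to the expansion. The main observation is that a connected residue has more edges than any sparse graph on the same vertices. Each step of the resulting recurrence has two unknown series, and this observation lets us separate them by degree.

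For asymptotic counting, a vertex is removable if it has degree two, and the exception set is the core. This reduces the problem to counting cores and counting the layers that evaporate. Counting graphs from the core outward follows Pittel and Wormald~\cite{PW03,PW05}, and the layers form an acyclic digraph as in Robinson's enumeration~\cite{Robinson}. The main work is to prove that almost every graph with $u$ vertices, $2u-3$ edges, and minimum degree at least $3$ is a Laman graph.

\subsection{Overview of the Paper}

Section~\ref{sec:counting} states the recurrences, and Section~\ref{sec:values} works out their first values. We prove Theorem~\ref{thm:labeled} in Section~\ref{sec:proof} and Theorem~\ref{thm:unlabeled} in Section~\ref{sec:unlabeled}. Section~\ref{sec:asymptotic} proves Theorem~\ref{thm:asymptotic} and is independent of the algorithms.

\section{Preliminaries}

Graphs are finite and simple, and $[n]=\{1,\dots,n\}$. We write $v(G)$ and $|G|$ for the numbers of vertices and edges of $G$. When the vertex set is fixed, we identify a graph with its edge set. Logarithms are natural.

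Fix $k$ and $\ell$ as in Theorem~\ref{thm:labeled}, and say \emph{sparse} for $(k,\ell)$-sparse. Since $\ell\ge0$, a disjoint union is sparse if and only if each of its parts is.

\begin{definition}
A \emph{circuit} is a non-sparse graph all of whose proper subgraphs are sparse.
\end{definition}

A graph is sparse if and only if it contains no circuit, and a circuit $Z$ satisfies $|Z|\ge kv(Z)-\ell+1$. For $(k,\ell)=(2,3)$, a circuit has at least four vertices. It also has minimum degree at least $3$, since deleting a vertex of smaller degree would leave a non-sparse graph.

For a power series $S(y)$, we write $[S]_{\le d}$ for the sum of its terms of degree at most $d$.

\section{Counting labeled sparse graphs}\label{sec:counting}

\subsection{Setup for the counting algorithm}

\begin{definition}
An edge of $F$ \emph{evaporates} if it belongs to no circuit of $F$. We call $F$ a \emph{residue} if none of its edges evaporate. The \emph{weight} of $F$ is
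\[
\mu(F)=\sum_{F'\subseteq F}(-1)^{|F|-|F'|}\,\one[F'\text{ is sparse}],
\]
where the sum is over subsets of the edge set.
\end{definition}

\begin{definition}
The algorithm computes the following power series in $y$ for $n\ge1$. Let $p=y/(1+y)$.
\begin{enumerate}
\item $A_n=\sum_G y^{|G|}$, summed over the sparse graphs $G$ on $[n]$.
\item $P_n=A_n/(1+y)^{\binom n2}$.
\item $C_n=\sum_F\mu(F)\,p^{|F|}$, summed over the connected graphs $F$ on $[n]$.
\item $R_n=\sum_{j=1}^{n-1}\binom{n-1}{j-1}C_jP_{n-j}$.
\end{enumerate}
\end{definition}

The numbers that we want are the coefficients of $A_n$.

\subsection{Recurrences for the counting algorithm}

The base case is $A_1=P_1=C_1=1$. The next two lemmas are proved in Section~\ref{sec:proof}.

\begin{lemma}\label{lem:C}
For $n\ge1$, we have $C_n=P_n-R_n$.
\end{lemma}

\begin{lemma}\label{lem:A}
For $n\ge2$, we have $A_n=\big[(1+y)^{\binom n2}R_n\big]_{\le kn-\ell}$.
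\end{lemma}

The series $R_n$ involves only smaller indices. For $n=2,3,\dots$, the algorithm therefore computes $R_n$, $A_n$, $P_n$, and $C_n$, in this order.

\section{The first values}\label{sec:values}

The first few steps can be done by hand. Take $(k,\ell)=(2,3)$ and put $B_j=(1+y)^{\binom j2}C_j$. We have $B_2=B_3=0$, and for $n\le7$ the recurrences unfold to
\[
A_n=(1+y)^{\binom n2}+\sum_{j=4}^n\binom nj B_j\,(1+y)^{\binom n2-\binom j2}.
\]
The term $B_n$ cancels everything of degree above $2n-3$. This gives
\[
B_4=-y^6,\qquad B_5=-15y^8+10y^9+4y^{10},\qquad B_6=-537y^{10}+705y^{11}+\cdots.
\]
Hence $L_4=6$ and
\begin{align*}
L_5&=120-20=100,\\
L_6&=5005-1260-390=3355,\\
L_7&=352716-105105-39501-17619=190491.
\end{align*}

\section{Proof of Theorem~\ref{thm:labeled}}\label{sec:proof}

\subsection{Properties of residues}

\begin{lemma}\label{lem:weight}
If $F$ is not a residue, then $\mu(F)=0$. The weight of a graph is the product of the weights of its components.
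\end{lemma}

\begin{proof}
Suppose the edge $e$ evaporates. For every $F'\subseteq F-e$, the graphs $F'$ and $F'+e$ contain the same circuits, so their terms in $\mu(F)$ cancel. For the second statement, note that both the sign and the indicator in the definition of $\mu$ are products over the components of $F$.
\end{proof}

\begin{lemma}\label{lem:dense}
A connected residue $F$ with at least two vertices has more than $kv(F)-\ell$ edges.
\end{lemma}

\begin{proof}
We grow a subgraph $H$ of $F$ that satisfies $|H|\ge kv(H)-\ell+1$, starting from any circuit. Suppose $H$ is not spanning. Since $F$ is connected, some edge has exactly one end in $V(H)$. This edge lies in a circuit $Z$ of $F$. The set $W=V(Z)\cap V(H)$ is a nonempty proper subset of $V(Z)$.

We claim that $|Z[W]|\le k|W|-\ell+1$. If $Z[W]$ has an edge, this holds because $Z[W]$ is sparse. Otherwise it holds because $|W|\ge1$ and $\ell\le k+1$. It follows that at least $k(v(Z)-|W|)$ edges of $Z$ have an end outside $V(H)$. Replacing $H$ by $H\cup Z$ thus adds at least $k$ edges per new vertex, which preserves the inequality. We repeat until $H$ is spanning.
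\end{proof}

\subsection{Proofs of recurrences}

\begin{proof}[Proof of Lemma~\ref{lem:C}]
By M\"obius inversion, $\one[G\text{ is sparse}]=\sum_{F\subseteq G}\mu(F)$. Multiplying by $y^{|G|}$ and summing over all graphs $G$ on $[n]$ gives
\[
A_n=\sum_F\mu(F)\,y^{|F|}(1+y)^{\binom n2-|F|},\qquad\text{so}\qquad P_n=\sum_F\mu(F)\,p^{|F|},
\]
where $F$ ranges over all graphs on $[n]$. The connected graphs contribute $C_n$. By Lemma~\ref{lem:weight}, the graphs in which the component of vertex $1$ has $j<n$ vertices contribute $\binom{n-1}{j-1}C_jP_{n-j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:A}]
By Lemma~\ref{lem:C}, $A_n=(1+y)^{\binom n2}(R_n+C_n)$. By Lemmas~\ref{lem:weight} and~\ref{lem:dense}, $C_n$ is divisible by $y^{kn-\ell+1}$. The polynomial $A_n$ has degree at most $kn-\ell$, so truncating the identity at that degree proves the lemma.
\end{proof}

\subsection{Wrapping up the proof}

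To compute $A_n$, we work modulo $y^{kn+1}$. There are $O(n^2)$ products of series, and each takes $O(k^2n^2)$ operations. The coefficient of $y^i$ in $P_j$ or $C_j$ involves at most $(n^2+1)^i$ graphs $F$, and each contributes at most $4^i$ in absolute value. The coefficients that we need of $(1+y)^{\pm\binom j2}$ are at most $(n^2+kn)^{kn}$ in absolute value. Hence all numbers have $O(kn\log n)$ bits. This proves Theorem~\ref{thm:labeled}.

\section{Counting unlabeled sparse graphs}\label{sec:unlabeled}

For a permutation $\sigma$ of a finite vertex set, let $A_\sigma=\sum_Gy^{|G|}$, summed over the $\sigma$-invariant sparse graphs on that set. This depends only on the cycle type of $\sigma$. By Burnside's lemma, the unlabeled graphs are counted by $\frac1{n!}\sum_{\sigma\in S_n}A_\sigma$. It therefore suffices to compute $A_\sigma$ for each cycle type.

An invariant graph is a union of orbits $o$ of $\sigma$ on vertex pairs. Define
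\[
D_\sigma=\prod_o(1+y^{|o|}),\qquad P_\sigma=A_\sigma/D_\sigma,\qquad
\omega_\sigma(F)=\mu_\sigma(F)\prod_{o\subseteq F}\frac{y^{|o|}}{1+y^{|o|}}.
\]
Here $F$ is invariant, and $\mu_\sigma(F)$ is defined like $\mu(F)$, except that $F'$ must be invariant and the sign counts the orbits in $F\setminus F'$. M\"obius inversion gives $P_\sigma=\sum_F\omega_\sigma(F)$. Let $C_\sigma$ be the same sum restricted to connected $F$.

If an edge of an invariant graph $F$ evaporates, then so does its whole orbit. Adding or removing that orbit pairs up the terms of $\mu_\sigma(F)$, so $\mu_\sigma(F)=0$. By Lemma~\ref{lem:dense},
\begin{equation}\label{eq:valuation}
y^{kn-\ell+1}\text{ divides }C_\sigma\qquad\text{for }\sigma\in S_n,\ n\ge2.
\end{equation}

Let $z^\sigma=\prod_iz_i^{c_i}$, where $\sigma$ has $c_i$ cycles of length $i$. Put
\[
\mathcal P=1+\sum_{n\ge1}\frac1{n!}\sum_{\sigma\in S_n}P_\sigma z^\sigma,\qquad
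\mathcal C(z_1,z_2,\dots;y)=\sum_{n\ge1}\frac1{n!}\sum_{\sigma\in S_n}C_\sigma z^\sigma.
\]
The following is the usual cycle-index formula (see~\cite{HP}). We include a proof because our weights depend on $\sigma$.

\begin{lemma}\label{lem:polya}
We have $\mathcal P=\exp\Big(\sum_{j\ge1}\frac1j\,\mathcal C(z_j,z_{2j},\dots;y^j)\Big)$.
\end{lemma}

\begin{proof}
The permutation $\sigma$ permutes the components of an invariant graph $F$, and $\omega_\sigma(F)z^\sigma$ is a product over the orbits of components. By the exponential formula, it suffices to sum over the pairs $(\sigma,F)$ that have a single such orbit.

Suppose the orbit consists of $j$ components with $b$ vertices each. Mark one of them, with vertex set $V$, and let $\tau=\sigma^j|_V$. Restriction to $V$ is a bijection from the $\sigma$-invariant subgraphs of $F$ to the $\tau$-invariant subgraphs of $F[V]$. It preserves sparsity and inclusion, and it divides the size of each edge orbit by $j$. Hence $\omega_\sigma(F)$ is $\omega_\tau(F[V])$ with $y$ replaced by $y^j$. Also, $z^\sigma$ is $z^\tau$ with each $z_i$ replaced by $z_{ij}$.

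Identify $V$ with $[b]$ in increasing order. Each pair $(\tau,F[V])$ then arises from exactly $(jb)!/b!$ marked pairs on $[jb]$. Indeed, there are $(jb)!/b!^j$ ordered partitions into $j$ blocks, and $b!^{j-1}$ choices for the first $j-1$ bijections between consecutive blocks. Dividing by $(jb)!$ and by the $j$ possible marks gives the stated summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unlabeled}]
For $\sigma\in S_1$, we have $A_\sigma=C_\sigma=1$. Let $2\le b\le n$, and suppose $C_\tau$ is known for all permutations of fewer than $b$ points. For $\sigma\in S_b$, Lemma~\ref{lem:polya} gives $P_\sigma=C_\sigma+R_\sigma$, where $R_\sigma$ involves only known series. By~\eqref{eq:valuation}, we can compute
\[
A_\sigma=[D_\sigma R_\sigma]_{\le kb-\ell}\qquad\text{and then}\qquad C_\sigma=A_\sigma/D_\sigma-R_\sigma.
\]
We work modulo $y^{kn+1}$ and keep only the monomials $\prod_i z_i^{c_i}$ with $\sum_i ic_i\le n$. These correspond to partitions of integers up to $n$, so there are $e^{O(\sqrt n)}$ of them. The computation takes polynomially many operations on such truncated series, and their rational coefficients have polynomially many bits.
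\end{proof}

\section{Asymptotic counting of Laman graphs}\label{sec:asymptotic}

In this section $(k,\ell)=(2,3)$. Let $e_j(x)=\sum_{i\ge j}x^i/i!$. The equation for $\lambda$ is equivalent to $\lambda e_2(\lambda)=4e_3(\lambda)$. It says that the random variable $D$ with
\[
\Pr(D=i)=\frac{\lambda^i}{i!\,e_3(\lambda)}\qquad(i\ge3)
\]
has mean $4$. This mean increases strictly with $\lambda$, so the solution is unique, and substitution shows that $2.68<\lambda<2.69$. In particular, $s>1/2$. From the equation we obtain
\begin{equation}\label{eq:identities}
\begin{gathered}
e_2(\lambda)=\frac{\lambda^2}{2(1-s)},\qquad e_3(\lambda)=s\,e_2(\lambda),\qquad\gamma=\frac{e^{-2s}}{2(1-s)},\\
\Pr(D=3)=\tfrac43(1-s),\qquad \E[D(D-1)]=8(1+s),\qquad\operatorname{Var}D=4(2s-1).
\end{gathered}
\end{equation}
We also set
\[
\kappa=\frac{16\,e_3(\lambda)}{e^2\lambda^4}=\frac1{2e^2s(1-s)}.
\]

\subsection{Evaporation with the core as exception set}

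Let $X\subseteq[n]$ have size $u\ge2$. An \emph{extension} of $X$ assigns to each vertex $v\notin X$ a set of two \emph{parents} in $[n]\setminus\{v\}$, such that the digraph of arcs from vertices to their parents is acyclic. Let $E(n,u)$ be the number of extensions. To apply an extension to a graph on $X$, we join each vertex outside $X$ to its parents.

The resulting graph determines the extension once $X$ is given. Indeed, the vertices outside $X$ of degree two are exactly those that are nobody's parent, and their neighbors are their parents. We delete all of them at once and repeat. By acyclicity, this evaporation with exception set $X$ deletes every vertex outside $X$.

A \emph{candidate} is a graph with $u$ vertices, $2u-3$ edges, and minimum degree at least $3$. Let $N_u$ be the number of candidates on $[u]$, and let $N_u^*$ be the number of those that are Laman graphs. As a convention, put $N_2=1$. Define
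\[
T(n,u)=\binom nuN_u\,E(n,u)\qquad(2\le u\le n).
\]
An extension of a candidate has that candidate as its core. Thus, for $u\ge3$, there are exactly $T(n,u)$ graphs on $[n]$ that arise by extending a candidate with $u$ vertices.

\begin{lemma}\label{lem:decomposition}
For $u\ge3$, exactly $\binom nuN_u^*E(n,u)$ Laman graphs on $[n]$ have a core with $u$ vertices. At most $T(n,2)$ Laman graphs on $[n]$ have an empty core.
\end{lemma}

\begin{proof}
In a Laman graph on at least three vertices, a vertex of degree at most two has degree exactly two, and deleting it leaves a Laman graph. Repeating this, we reach either the core or a single edge. Hence a Laman graph is an extension of its core if the core is nonempty, and of an edge otherwise. Conversely, adding a vertex of degree two creates no circuit, so every extension of a Laman graph is a Laman graph.
\end{proof}

\begin{lemma}\label{lem:extensions}
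The number of extensions satisfies the following.
\begin{enumerate}
\item $E(n,u)\le(n^2/2)^{n-u}$.
\item If $2u\le n$, then $E(n,u)\le(n-u)^{n-u}(2u)^u\,n!/(2u)!$.
\item If $u/n\to s$, then $E(n,u)\sim(2s-1)\,e^{-(1-s)}(n^2/2)^{n-u}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is immediate. For (2), we run the evaporation backward. List $X$ in increasing order, and then repeatedly append the smallest unlisted vertex whose parents are both listed. For each $v\notin X$, record the two positions of its parents in the list. The list can be rebuilt step by step from this record, so the record determines the extension.

Let $b(v)$ be the larger position recorded for $v$, and let $\psi(b)=1/\max\{b,2u\}$. Since $b(v)$ is smaller than the position of $v$, we have $\prod_v\psi(b(v))\ge\prod_{i=u+1}^n\psi(i)$. Summing over records gives
\[
E(n,u)\prod_{i=u+1}^n\psi(i)\le\Big(\sum_{b=1}^n(b-1)\psi(b)\Big)^{n-u}\le(n-u)^{n-u},
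\]
which is (2).

For (3), choose the parent sets independently and uniformly, and let $\rho=2(1-s)<1$. Let $Z_i$ be the number of directed cycles of length $i\ge2$. Then $\E Z_i\to\rho^i/i$ and $\E Z_i\le(2(n-u)/(n-1))^i$. In a joint factorial moment of the $Z_i$, the tuples of vertex-disjoint cycles give the product of the limiting means. The other tuples contribute $O(1/n)$, because their union has more arcs than vertices. Hence any finitely many $Z_i$ converge to independent Poisson variables. The geometric bound on $\E Z_i$ controls the long cycles. The probability of acyclicity therefore tends to
\[
\exp\Big(-\sum_{i\ge2}\rho^i/i\Big)=(1-\rho)e^\rho.
\]
Multiplying by $\binom{n-1}2^{n-u}\sim e^{-3(1-s)}(n^2/2)^{n-u}$ proves (3).
\end{proof}

To count candidates we use the pairing model, as in~\cite{PW03}. Let $M=4u-6$. Choose degrees $d_1,\dots,d_u$ as independent copies of $D$, conditioned on having sum $M$. Give vertex $i$ a set of $d_i$ points, and take a uniformly random perfect matching of the $M$ points. Conditioned on being simple, the resulting graph is a uniformly random candidate.

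\begin{lemma}\label{lem:candidates}
We have $N_u=O\big((\kappa u^2)^u\big)$, and
\[
N_u\sim\frac{\sqrt2\,\lambda^6}{(4u)^3}\cdot\frac{e^{-(1+s)-(1+s)^2}}{\sqrt{8\pi(2s-1)u}}\cdot(\kappa u^2)^u.
\]
Moreover, the probability that the pairing is simple tends to a positive constant.
\end{lemma}

\begin{proof}
A simple graph with degrees $d_i$ comes from $\prod_id_i!$ pairings. Therefore
\[
N_u=(M-1)!!\;e_3(\lambda)^u\lambda^{-M}\,\Pr(D_1+\dots+D_u=M)\,\Pr(\text{simple}),
\]
where the $D_i$ are independent copies of $D$. Stirling's formula gives $(M-1)!!\sim\sqrt2\,(4u/e)^{2u}(4u)^{-3}$. By the local limit theorem, the first probability is asymptotic to $(2\pi u\operatorname{Var}D)^{-1/2}$.

The conditioning event thus has probability $\Theta(u^{-1/2})$, while Chebyshev's inequality bounds deviations of averages by $O(1/u)$. So under the conditioning we still have, in probability,
\begin{equation}\label{eq:degrees}
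\frac1u\sum_id_i(d_i-1)\to8(1+s),\qquad\frac1u\,\#\{i:d_i=3\}\to\tfrac43(1-s),\qquad\frac1u\sum_i2^{d_i}\to\E2^D.
\end{equation}
In particular, $\max_id_i=O(\log u)$ with high probability. For positive degrees with $\max_i d_i=O(\log u)$ and bounded $\eta=\sum_i d_i(d_i-1)/\sum_i d_i$, the pairing is simple with probability $e^{-\eta/2-\eta^2/4}+o(1)$~\cite{Janson}. Here $\eta\to2(1+s)$, and the lemma follows.
\end{proof}

Let $H(t)=-t\log t-(1-t)\log(1-t)$, and define
\[
f(t)=\begin{cases}
-1-t\log\big(4s(1-s)\big)&\text{if }0\le t\le\frac12,\\
H(t)+t\log(\kappa t^2)-(1-t)\log2&\text{if }\frac12\le t\le1.
\end{cases}
\]
The two expressions agree at $1/2$. The first is strictly increasing, and the second has derivative $\log\frac{t(1-t)}{s(1-s)}$. Hence $f$ is continuous and has its unique maximum at $s$, with
\[
f(s)=\log\gamma,\qquad f''(s)=-\frac{2s-1}{s(1-s)}.
\]

\begin{lemma}\label{lem:terms}
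Uniformly for $2\le u\le n$, we have $T(n,u)=O\big(n^{2n+1}e^{nf(u/n)}\big)$. If $u/n\to s$, then
\[
T(n,u)\sim\sqrt{\frac{2s-1}{2\pi ns(1-s)}}\cdot\frac{\lambda^{5/2}}{\sqrt\pi}\,e^{-2-(1+s)^2}\,n^{2n-7/2}\,e^{nf(u/n)}.
\]
\end{lemma}

\begin{proof}
For $2u\ge n$, combine $\binom nu\le e^{nH(u/n)}$ with Lemma~\ref{lem:candidates} and Lemma~\ref{lem:extensions}(1). For $2u\le n$, use Lemma~\ref{lem:extensions}(2) and $j!\ge(j/e)^j$ to obtain
\[
T(n,u)=O\big(n!^2\,e^{n+2u}(\kappa/2)^u\big)=O\big(n^{2n+1}e^{-n}(4s(1-s))^{-u}\big).
\]
For the last statement, multiply $\binom nu\sim e^{nH(u/n)}/\sqrt{2\pi ns(1-s)}$ by the estimates in Lemma~\ref{lem:extensions}(3) and Lemma~\ref{lem:candidates}, and use $4u\sim\lambda n$.
\end{proof}

\subsection{Almost every candidate is a Laman graph}

A vertex set $W$ is \emph{violating} if $|W|\ge2$ and $W$ spans at least $2|W|-2$ edges. A candidate is a Laman graph if and only if it has no violating set. We first exclude very small and very large violating sets.

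\begin{lemma}\label{lem:extreme}
There is an $\eps>0$ such that, with probability $1-o(1)$, a uniformly random candidate on $[u]$ has no violating set $W$ with $|W|\le\eps u$ or $|W|\ge(1-\eps)u$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:candidates}, it suffices to show that the pairing is simple and has such a set with probability $o(1)$. We fix degree sequences satisfying~\eqref{eq:degrees}, so that $\sum_i2^{d_i}\le Ku$ for a constant $K$. Any $h$ prescribed pairs of points occur with probability at most $(M-2h)^{-h}$.

\emph{Small sets.} A violating set in a simple graph has $r\ge4$ vertices, so it spans at least $h=\lceil3r/2\rceil$ edges. For $r\le\eps u$, the expected number of $r$-sets spanning at least $h$ edges is at most
\[
\frac{(Ku)^r}{r!}\cdot\frac{(2h-1)!!}{(M-2h)^h}\le\Big(\frac{eKu}r\Big)^r\Big(\frac{2r}u\Big)^{3r/2}=\Big(2^{3/2}eK\sqrt{r/u}\Big)^r.
\]
For small $\eps$, the sum over $4\le r\le\eps u$ tends to zero.

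\emph{Large sets.} The complement of a violating set is a nonempty set $S$ that meets at most $2|S|-1$ edges. Pass to a minimal nonempty subset with this property, and call it $S$ again. Let $r=|S|\le\eps u$. Since all degrees are at least $3$, we have $r\ge2$. Every $v\in S$ has $a_v\ge2$ neighbors in $S$. Otherwise $v$ would have two edges leaving $S$, and we could remove $v$ from $S$.

Let $S$ span $h=r+j$ edges. It meets $\sum_{v\in S}d_v-h\le2r-1$ edges, so $\sum_{v\in S}(d_v-3)\le j-1$. Together with $\sum_{v\in S}(a_v-2)=2j$ and $a_v\le d_v$, this gives
\[
1\le j\le r\qquad\text{and}\qquad\sum_{v\in S}(d_v+a_v-5)\le3j.
\]
For a fixed $z\in(0,1)$ and large $u$, we have
\[
\sum_{v=1}^u\sum_{a\ge2}\binom{d_v}az^{d_v+a-5}\le3\,\#\{v:d_v=3\}+zKu\le bu,\qquad\text{where }b=4(1-s)+(K+1)z.
\]
Thus there are at most $z^{-3j}(bu)^r/r!$ ways to choose $S$ and the $2h$ points that are paired inside $S$. Assume $\eps\le1/4$. We have $(2h-1)!!\le\sqrt2\,(2h/e)^h$, $M-2h\ge4(1-2\eps)u$, and $(h/r)^r\le e^j$. The expected number of such sets $S$ is therefore at most
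\[
z^{-3j}\,\frac{(bu)^r}{r!}\cdot\frac{(2h-1)!!}{(M-2h)^h}\le\sqrt2\,\Big(\frac b{2(1-2\eps)}\Big)^r\Big(\frac{2r}{z^3u}\Big)^j.
\]
Since $2(1-s)<1$, we can choose $z$ and then $\eps\le z^3/4$ so that $b<2(1-2\eps)$. The sum over $j\ge1$ and $r\le\eps u$ is then $O(1/u)$.
\end{proof}

For sets of intermediate size, we realize a random candidate as the core of a larger random graph. Call a vertex set $A$ \emph{closed} if every vertex outside $A$ has at most one neighbor in $A$. Let
\[
Q(x)=1-(1+x)e^{-x},\qquad w=Q(\lambda),\qquad
I(\alpha,q)=\alpha\log\frac\alpha q+(1-\alpha)\log\frac{1-\alpha}{1-q}.
\]
Recall that $I(\alpha,q)\ge0$, with equality only if $\alpha=q$.

\begin{lemma}\label{lem:closed}
Fix $\delta>0$. Let $a=\alpha\nu$ be an integer, where $\alpha\in[\delta,1]$, and let $\theta\in[\delta,5]$ and $x=\theta\alpha$. Let $\mathcal F$ be an isomorphism-closed family of $a^{2a}e^{\varphi a}$ graphs on $[a]$, each with $2a-3$ edges. In $G(\nu,\theta/\nu)$, the expected number of closed sets that induce a copy of a member of $\mathcal F$ is $\exp(\nu\Psi+O(\log\nu))$, where
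\[
\Psi=-I(\alpha,Q(x))-\alpha\log\frac{Q(x)e^{x/2}}{\gamma x^2}-\alpha(\log\gamma-\varphi).
\]
If $\varphi\le\log\gamma$, then $\Psi\le0$, with equality exactly when $x=\lambda$, $\alpha=w$, and $\varphi=\log\gamma$.
\end{lemma}

\begin{proof}
With $q=\theta/\nu$, the expectation equals
\[
\binom\nu a|\mathcal F|\,q^{2a-3}(1-q)^{\binom a2-2a+3}\big((1-q)^a+aq(1-q)^{a-1}\big)^{\nu-a}.
\]
Up to an error of $O(\log\nu)$, its logarithm is
\[
\nu\big(H(\alpha)+\alpha(\varphi+2\log x-x/2)+(1-\alpha)\log(1-Q(x))\big)=\nu\Psi.
\]
The function $Q(x)e^{x/2}/x^2=\int_0^1te^{x(1/2-t)}\,dt$ is strictly convex. Its logarithmic derivative is $x/e_2(x)+1/2-2/x$. By~\eqref{eq:identities}, this derivative vanishes at $\lambda$, where the function equals $\gamma$. So each of the three terms of $\Psi$ is nonpositive, and they all vanish exactly in the stated case.
\end{proof}

\begin{proposition}\label{prop:almost}
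As $u\to\infty$, we have $N_u^*\sim N_u$.
\end{proposition}

\begin{proof}
Let $\eps$ be as in Lemma~\ref{lem:extreme}. Put $a_0=\lceil u/s\rceil$, $\nu=\lceil a_0/w\rceil$, and $\theta_0=\lambda/w\approx3.59$. Order the pairs of $[\nu]$ uniformly at random, and let $G_m$ consist of the first $m$ pairs. Stopping at an independent binomial time gives a graph $G$ distributed as $G(\nu,\theta_0/\nu)$.

\medskip
\emph{Step 1: the core of $G$.} Let $\mathcal A$ be the event that the core of $G$ is a candidate with $u$ vertices. The core has vertex set $U$ exactly when $G[U]$ has minimum degree at least $3$ and the other vertices can be deleted one at a time while having degree at most two. The latter condition does not involve pairs inside $U$. So, given $\mathcal A$, the core is a uniformly random candidate on its vertex set, as in~\cite{PSW}.

We claim that $\Pr(\mathcal A)\ge e^{-o(u)}$. Let $\mathcal F$ consist of the $T(a_0,u)$ extensions of $u$-vertex candidates on $[a_0]$. For a set $A$ of size $a_0$, consider the event that $A$ is closed, that $G[A]$ is a copy of a member of $\mathcal F$, and that $G-A$ is a forest. The last condition is independent of the first two. Its probability is bounded away from zero~\cite{ER}, because the mean degree in $G-A$ tends to
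\[
\theta_0(1-w)=\frac{(4-\lambda)(1+\lambda)}{2\lambda}<1.
\]
On this event we can delete $G-A$ leaf by leaf, and each deleted vertex has degree at most two. Hence $G$ and $G[A]$ have the same core, and $\mathcal A$ holds. Furthermore, $A$ is the smallest closed set containing that core, so the events for different $A$ are disjoint. By Lemmas~\ref{lem:terms} and~\ref{lem:closed}, their probabilities sum to $e^{-o(u)}$.

\medskip
\emph{Step 2: an unlikely event.} Let $\mathcal B$ be the event that some $G_m$ with $m\le2\nu$ has a closed set $A$ such that $|A|\ge\eps u$ and $G_m[A]$ is a Laman graph whose core has fewer than $(1-\eps)u$ vertices. We claim that $\Pr(\mathcal B)\le e^{-\Omega(u)}$.

There are $O(\nu^3)$ choices for $m$, for $a=|A|$, and for the core size $u'$. Fix them, and note that we may assume $m\ge2a-3$. We pass from $G_m$ to $G(\nu,\theta/\nu)$ with $\theta/\nu=m/\binom\nu2$. This loses a factor of at most $\binom\nu2+1$, since $m$ is a mode of the number of edges. Let $t=\max\{u',2\}/a$. By Lemmas~\ref{lem:decomposition} and~\ref{lem:terms}, there are at most $a^{2a}e^{af(t)+O(\log a)}$ choices for the graph on $A$.

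For a constant $\delta>0$ and all large $u$, the parameters lie in the compact set
\[
\alpha\in[\delta,1],\qquad\theta\in[\delta,5],\qquad t\in[0,1],\qquad\alpha t\le(1-\eps/2)ws.
\]
With $\varphi=f(t)$, the function $\Psi$ is continuous on this set. It is also negative there, because $\Psi=0$ would force $\alpha=w$ and $t=s$. The claim now follows from Lemma~\ref{lem:closed} and a union bound.

\medskip
\emph{Step 3: comparing the events.} Suppose $\mathcal A$ holds, the core of $G$ is not a Laman graph, and all violating sets of the core have size strictly between $\eps u$ and $(1-\eps)u$. We show that $\mathcal B$ holds.

Let $m$ be the last index for which $G_m$ is sparse. Then $m\le2\nu$, and $G_{m+1}\subseteq G$ contains a circuit $Z$ through its newest edge. Since $Z$ has minimum degree at least $3$, it lies in the core of $G$. Hence $v(Z)>\eps u$. The graph $G_m[V(Z)]$ is sparse and has at least $2v(Z)-3$ edges, so it is a Laman graph. Starting from $V(Z)$, repeatedly add a vertex with at least two neighbors in the current set, working in $G_m$. By sparsity, each such vertex has exactly two. We end with a closed set $A$ for which $G_m[A]$ is a Laman graph.

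The graph $G_{m+1}[A]$ has $2|A|-2$ edges. Deleting vertices of degree at most two shows that its core, which contains $Z$, has a violating vertex set. This core lies in the core of $G$, so it has fewer than $(1-\eps)u$ vertices. It also contains the core of $G_m[A]$. Thus $\mathcal B$ holds.

By Lemma~\ref{lem:extreme}, we conclude that $1-N_u^*/N_u\le o(1)+\Pr(\mathcal B)/\Pr(\mathcal A)=o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:asymptotic}}

We sum the counts of Lemma~\ref{lem:decomposition} over $u$. The function $f$ has a unique maximum at $s$, and $f''(s)<0$. By Lemma~\ref{lem:terms}, the terms with $|u-sn|>n^{3/5}$, including the graphs with an empty core, contribute at most $n^{2n}\gamma^n\exp(-\Omega(n^{1/5}))$ in total.

For $|u-sn|\le n^{3/5}$, we have uniformly
\[
nf(u/n)=n\log\gamma-\frac{2s-1}{2s(1-s)}\cdot\frac{(u-sn)^2}n+o(1).
\]
By Proposition~\ref{prop:almost} and Lemma~\ref{lem:terms}, the number of Laman graphs whose core has $u$ vertices is then asymptotic to
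\[
\frac{\lambda^{5/2}}{\sqrt\pi}\,e^{-2-(1+s)^2}\gamma^nn^{2n-7/2}
\]
times the value at $u$ of the normal density with mean $sn$ and variance $ns(1-s)/(2s-1)$. Summing over $u$ gives the formula for $L_n$ and the limit law for $U_n$. Finally, $\Pr(U_n=0)\le T(n,2)/L_n=e^{-\Omega(n)}$, because $f(0)<f(s)$. \qed

\section{Conclusion}

We have shown that labeled Laman graphs can be counted with $O(n^4)$ arithmetic operations and unlabeled ones in time $e^{O(\sqrt n)}$, and we have found the asymptotic number of labeled Laman graphs.

The exact algorithms use $\ell\le k+1$ in Lemma~\ref{lem:dense}. For larger $\ell$, a chain of circuits glued at single vertices has too few edges, and we do not know whether polynomial-time counting is possible. Our recurrence also does not count the rigid graphs that have redundant edges. Two further problems are to find the asymptotic number of unlabeled Laman graphs, and to count minimally rigid graphs in three dimensions, where a circuit of the rigidity matroid can be flexible.

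\begin{thebibliography}{99}\small

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan, and C. Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. In \emph{STOC}, 2019.

\bibitem{CSW} J. A. Cain, P. Sanders, and N. Wormald. The random graph threshold for $k$-orientability and a fast algorithm for optimal multiple-choice allocation. In \emph{SODA}, 2007.

\bibitem{Capco} J. Capco, M. Gallet, G. Grasegger, C. Koutschan, N. Lubbes, and J. Schicho. The number of realizations of a Laman graph. \emph{SIAM J. Appl. Algebra Geom.}, 2, 2018.

\bibitem{ER} P. Erd\H{o}s and A. R\'enyi. On the evolution of random graphs. \emph{Publ. Math. Inst. Hungar. Acad. Sci.}, 5, 1960.

\bibitem{FR} D. Fernholz and V. Ramachandran. The $k$-orientability thresholds for $G_{n,p}$. In \emph{SODA}, 2007.

\bibitem{Hakimi} S. L. Hakimi. On the degrees of the vertices of a directed graph. \emph{J. Franklin Inst.}, 279, 1965.

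\bibitem{HP} F. Harary and E. M. Palmer. \emph{Graphical Enumeration}. Academic Press, 1973.

\bibitem{HLV} \'U. H\'ebert-Johnson, D. Lokshtanov, and E. Vigoda. Counting and sampling labeled chordal graphs in polynomial time. arXiv:2308.09703, 2023.

\bibitem{Henneberg} L. Henneberg. \emph{Die graphische Statik der starren Systeme}. Teubner, 1911.

\bibitem{Janson} S. Janson. The probability that a random multigraph is simple. \emph{Combin. Probab. Comput.}, 18, 2009.

\bibitem{KMT} S. P. Kasiviswanathan, C. Moore, and L. Theran. The rigidity transition in random graphs. In \emph{SODA}, 2011.

\bibitem{Laman} G. Laman. On graphs and rigidity of plane skeletal structures. \emph{J. Engrg. Math.}, 4, 1970.

\bibitem{LS} A. Lee and I. Streinu. Pebble game algorithms and sparse graphs. \emph{Discrete Math.}, 308, 2008.

\bibitem{NW} C. St. J. A. Nash-Williams. Decomposition of finite graphs into forests. \emph{J. London Math. Soc.}, 39, 1964.

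\bibitem{OEIS} OEIS Foundation. Sequence A227117. \emph{The On-Line Encyclopedia of Integer Sequences}.

\bibitem{PSW} B. Pittel, J. Spencer, and N. Wormald. Sudden emergence of a giant $k$-core in a random graph. \emph{J. Combin. Theory Ser. B}, 67, 1996.

\bibitem{PW03} B. Pittel and N. C. Wormald. Asymptotic enumeration of sparse graphs with a minimum degree constraint. \emph{J. Combin. Theory Ser. A}, 101, 2003.

\bibitem{PW05} B. Pittel and N. C. Wormald. Counting connected graphs inside-out. \emph{J. Combin. Theory Ser. B}, 93, 2005.

\bibitem{PG} H. Pollaczek-Geiringer. \"Uber die Gliederung ebener Fachwerke. \emph{Z. Angew. Math. Mech.}, 7, 1927.

\bibitem{Robinson} R. W. Robinson. Counting labeled acyclic digraphs. In \emph{New Directions in the Theory of Graphs}. Academic Press, 1973.

\bibitem{SS} A. D. Scott and A. D. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. \emph{J. Stat. Phys.}, 118, 2005.

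\bibitem{Theran} L. Theran. Rigid components of random graphs. In \emph{CCCG}, 2009.

\bibitem{Zou} K. Zou, Y. Wang, Y. Chang, Y. Wang, and O. Ku\v{z}elka. Exact counting and sampling of labeled graphs of bounded treewidth with MSO properties. arXiv:2612.00871, 2026.

\end{thebibliography}

\end{document}
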